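\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

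\begin{document}

\title{A Vinogradov-type theorem in the Carmichael numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large odd integer $n$ is a sum of three
Carmichael numbers, in $n^{2-o(1)}$ ways, and that almost every even integer is
a sum of two. The proof uses the circle method to compare a random product of
primes with the uniform distribution on an interval. It takes as input two
recent theorems of OpenAI: a zero-free half-plane for Dirichlet $L$-functions
and a Type II estimate for shifted primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the work of Alford, Granville and Pomerance \cite{AGP}, a good deal has
been learnt about the distribution of \emph{Carmichael numbers}, the composite
integers $N$ such that $a^N\equiv a \bmod N$ for every $a$. By Korselt's
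criterion, these are the squarefree composite $N$ satisfying
\begin{equation}\label{korselt}
p-1\mid N-1\qquad\text{for every prime } p\mid N.
\end{equation}
The lower bound $x^{2/7}$ of \cite{AGP} for their number up to $x$ was improved
by Harman \cite{Harman} and Lichtman \cite{Lichtman}. Erd\H{o}s's conjecture
\cite{Erdos} that this number is $x^{1-o(1)}$ has now been established; see
\cite{Granville}, which gives a second proof and refers to the first.

Far less is understood about their additive behaviour. We know of no earlier
result showing that the Carmichael numbers form an asymptotic basis of any
finite order. Our main result settles the ternary Goldbach problem for them,
for large integers, as Vinogradov \cite{Vinogradov} did for the primes.

\begin{theorem}\label{thm:three}
Every sufficiently large odd integer $n$ is a sum of three Carmichael numbers.
For any $\varepsilon>0$, the number of such representations is at least
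$n^{2-\varepsilon}$ once $n$ is large enough in terms of $\varepsilon$.
\end{theorem}

Carmichael numbers are odd and have density zero, so the number of summands
cannot be lowered. The exponent $2$ is also best possible. Subtracting the
Carmichael number $561$ from an even integer gives the following.

\begin{corollary}
Every sufficiently large integer is a sum of at most four Carmichael numbers.
\end{corollary}

For most even integers, two summands are enough.

\begin{theorem}\label{thm:two}
All but $O(X(\log\log X)^{-2/3})$ even integers up to $X$ are sums of two
Carmichael numbers.
\end{theorem}

The closest earlier results concern progressions and short intervals.
Matom\"aki \cite{Matomaki} and Wright \cite{Wright} found Carmichael numbers in
reduced residue classes. Larsen treated all possible residue classes
\cite{LarsenAP} and proved Bertrand's postulate for Carmichael numbers
\cite{LarsenB}. These results do not lead to Theorem~\ref{thm:three}, and
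neither does the count $x^{1-o(1)}$. Indeed, Erd\H{o}s's construction secures
\eqref{korselt} by making $N\equiv1$ modulo a large integer $M$ divisible by
every $p-1$. Three numbers made in this way can only add up to an integer
congruent to $3$ modulo $M$. We therefore need three constructions with coprime
moduli, each of which is equidistributed to the moduli of the other two.

Our use of the circle method has its origin in additive problems with smooth
numbers. We expand additive characters into multiplicative ones on wide major
arcs, as in Lagarias and Soundararajan \cite{LS}; see also Harper
\cite{Harper}. The comparison with an interval, after passing to a progression,
is the $W$-trick of Green \cite{Green}.

Two of our inputs, Theorems~\ref{thm:qrh} and~\ref{thm:typeII} below, come from
the preprints \cite{QRH} and \cite{PD} of September 2026. Our theorems depend
on them. We use them as stated there and do not reprove them. Everything else
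that the proof requires is in the refereed literature.

\section{The structure of the proof}

Fix $0<\theta\leq10^{-5}$, let $X$ be large, and put
\[
P=(\log X)^{1/\theta},\qquad L=\log P,\qquad Q=\exp(L^3).
\]
Thus $\log X=P^\theta$. The letters $p$ and $\ell$ denote primes, and an integer
is \emph{$y$-rough} if it has no prime factor $\ell\leq y$. We write
$e(x)=e^{2\pi ix}$ and $\hat f(\alpha)=\sum_k f(k)e(\alpha k)$ for
$\alpha\in\T=\R/\mathbb{Z}$. Implied constants may depend on $\theta$ and on the
constant $C$ in the next definition.

\begin{definition}[Supply]
A \emph{$C$-supply} consists of sets $\cP_1,\cP_2,\cP_3$ of primes in $(P,3P]$
and pairwise disjoint sets $\cL_1,\cL_2,\cL_3$ of primes in
$[\exp(L^{1/10}),P^{\theta/2}]$, such that $|\cP_i|\geq PL^{-C}$ and, for each
$p\in\cP_i$, all prime factors of $(p-1)/2$ lie in $\cL_i$.
\end{definition}

Every member of $\cP_i$ is congruent to $11$ modulo $12$. The following is
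proved in \S\ref{sec:shifted}.

\begin{proposition}[Existence of a supply]\label{prop:supply}
There is a constant $C=C(\theta)$ such that a $C$-supply exists for all large
$P$.
\end{proposition}

Set
\[
W_0=\prod_{\ell\leq P^{\theta/2}}\ell^{\lfloor\log(3P)/\log\ell\rfloor}.
\]
Then $12\mid W_0$, and $p-1\mid W_0$ for every $p\in\cP_i$. Also
$\log W_0\ll P^{\theta/2}$, so $W_0=X^{o(1)}$. Most of the paper is spent on
the next result.

\begin{proposition}[Comparison with an interval]\label{prop:model}
Let a $C$-supply and $e_1,e_2,e_3\in\{5,7,11,13\}$ be given, with $X$ large in
terms of $\theta$ and $C$. There are pairwise coprime $P^2$-rough integers
$R_1,R_2,R_3\leq\exp(L^{106})$ and random positive integers $N_1,N_2,N_3$ with
the following properties. Put
\[
W=W_0R_1R_2R_3,\qquad U=X/W,\qquad
M_i=R_i\prod_{\ell\in\cL_i,\ \ell^j\|W_0}\ell^j,
\]
and let $\mu$ be the uniform probability measure on the integers in $(U/10,U]$.
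\begin{enumerate}[(i)]
\item Every value of $N_i$ that is congruent to $1$ modulo $M_i$ is a
Carmichael number.
\item $\Pr(N_i=m)\leq X^{-1+5\theta}$ for all $m$.
\item Whenever $b_i\in[1,W]$ satisfy $(b_i,W)=1$ and $b_i\equiv e_i\bmod 12$,
the functions
\[
\nu_i(k)=\tfrac14\varphi(W)\Pr(N_i=Wk+b_i)
\]
satisfy
\[
\int_\T|\hat\nu_1\hat\nu_2\hat\nu_3-\hat\mu^3|\ll\frac1{UL^{1/3}},
\qquad
\int_\T|\hat\nu_1\hat\nu_2-\hat\mu^2|^2\ll\frac1{UL^{2/3}}.
\]
\end{enumerate}
\end{proposition}

Note that $W=X^{o(1)}$, and that the $M_i$ are pairwise coprime divisors of $W$
which are coprime to $6$.

Almost all prime factors of $N_i$ will come from $\cP_i$. We know little about
the distribution of this set, and some Dirichlet characters may be constant on
it. We show in \S\ref{sec:characters} that few characters can be biased in this
way. In \S\ref{sec:construction} we remove their influence with a small number
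of auxiliary primes. There are so few of these that their predecessors need not
be smooth: they are simply absorbed into $R_i$. Both steps use the following
theorem.

\begin{quoted}[{\cite[Theorem 1.1]{QRH}}]\label{thm:qrh}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{quoted}

The exponential sums are analysed in \S\ref{sec:sums}. We complete the proof of
Proposition~\ref{prop:model} in \S\ref{sec:model}, and deduce the theorems in
\S\ref{sec:end}.

We shall also need the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}.
Given a set of odd sifting primes $\ell\leq y$ and a level $y^s$ with $s\geq1$,
it provides weights $|\lambda_d^\pm|\leq1$, supported on squarefree products
$d\leq y^s$ of sifting primes. The indicator that $n$ has no sifting prime
factor lies between $\sum_{d\mid n}\lambda_d^-$ and
$\sum_{d\mid n}\lambda_d^+$, and
\begin{equation}\label{FL}
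\sum_d\frac{\lambda_d^\pm}{\varphi(d)}
=(1+O(e^{-s}))\prod_{\ell\text{ sifting}}\Big(1-\frac1{\ell-1}\Big),
\end{equation}
with an absolute implied constant.

\section{Smooth shifted primes}\label{sec:shifted}

Primes with very smooth predecessors are produced in \cite{SSP} and \cite{PD}.
The main theorems of those papers do not restrict the small prime factors of
$p-1$, as we must. We obtain Proposition~\ref{prop:supply} by inserting two
estimates into Chebyshev's identity $\log n=\sum_{m\mid n}\Lambda(m)$.

Let $z=\exp(L^{0.24})$ and $V=\prod_{\ell\leq z}(1-1/\ell)$. Given fixed numbers
$0.1<a_1<\dots<a_K<0.2$, let $\cG_j$ be the set of primes in
$[\exp(L^{a_j}),\exp(2L^{a_j})]$, and let $\cG$ be the union of these sets.
Write $n_j(h)$ for the number of primes in $\cG_j$ that divide $h$, and put
\[
\Omega(h)=\prod_{j\leq K}
\frac{2^{1-n_j(h)}n_j(h)}{\sum_{\ell\in\cG_j}1/\ell}.
\]
Each denominator is $\log2+o(1)$, so $0\leq\Omega\ll_K1$. The first estimate is
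the ``one-sided marked Type II estimate'' of \cite{PD}, with $q=1/2$ and $v=0$
in the notation of that paper.

\begin{quoted}[{\cite[Theorem 3.1]{PD}}]\label{thm:typeII}
Fix $\sigma,D>0$, let $K$ be sufficiently large in terms of them, and fix
$a_1,\dots,a_K$ as above. Suppose that $H_1,H_2\geq P^\sigma$ and
$H_1H_2\asymp P$. Let $I\subset[H_1,2H_1]$ be an interval, and let
$|\beta_k|\leq1$ be supported on $z$-rough integers in $[H_2,2H_2]$. If
$|F|\leq1$ and $F(\ell h)=F(h)$ for all $\ell\in\cG$, then
\[
\sum_{m\in I}\sum_k
\Big(1_{m\text{ prime}}-\frac{1_{m\text{ is $z$-rough}}}{V\log m}\Big)
\beta_kF(mk-1)\Omega(mk-1)\ll PL^{-D}.
\]
The implied constant depends only on the fixed parameters.
\end{quoted}

The second is a special case of a theorem of Fouvry and Radziwi\l\l{}. Their
result allows a Siegel--Walfisz factor of length $y$ and moduli of size $q$
whenever $\exp(L^\varepsilon)\leq y\leq q^{-11/12}P^{17/36-\varepsilon}$.

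\begin{quoted}[{\cite[Corollary 1.1]{FR}}]\label{thm:typeI}
Fix $0<\eta\leq1/300$ and put $y=P^\eta$. Let $\alpha_m=O(1)$, and let
$a(h)=\sum_{h=m\ell,\ y<\ell\leq2y}\alpha_m$ for $P<h\leq2P$, with $a(h)=0$
otherwise. For every fixed $D$,
\[
\sum_{d\leq P^{0.51}}\Big|\sum_{h\equiv-1\bmod d}a(h)
-\frac1{\varphi(d)}\sum_{(h,d)=1}a(h)\Big|\ll PL^{-D}.
\]
\end{quoted}

\begin{proof}[Proof of Proposition \ref{prop:supply}]
Fix $i\in\{1,2,3\}$, and put $\eta=3^{-i}\theta/2$ and $y=P^\eta$. Choose an
integer $J$ with $1.2\eta<(1-\eta)/J<1.8\eta$. Let $\sigma$ be a small absolute
constant, chosen at the end. Take $K$ from Theorem~\ref{thm:typeII} with
$D=3J+12$, and take all the $a_j$ in $(0.07+0.03i,\,0.1+0.03i)$. Let $\cL_i$
consist of $\cG$ and the primes in $(y,y^2]$. For large $P$ the three sets
$\cL_i$ are disjoint and lie in the required range.

Let $F(h)=1$ if removing from $h$ all its prime factors in $\cG$ leaves a number
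$2\ell u$, where $y<\ell\leq2y$ and all prime factors of $u$ lie in $(2y,y^2]$.
Otherwise let $F(h)=0$. Put
\[
a(h)=F(h)\Omega(h)1_{P<h\leq2P},\qquad A=\sum_ha(h).
\]
Consider $h=2g\ell u$, where $g$ is a product of one prime from each $\cG_j$ and
$u$ is a product of $J$ primes of comparable size. Given $g$ and $\ell$, the
prime number theorem provides $\gg P/(g\ell L^J)$ choices of $u$. Hence
\begin{equation}\label{mass}
A\gg PL^{-J-1}.
\end{equation}
As $a$ is bounded, it is enough to show that $\sum_pa(p-1)\log p\gg A$.

For odd $d$ write $\sum_{d\mid h+1}a(h)=A/\varphi(d)+E_d$. The odd prime factors
of any $h$ in the support of $a$ are at least $\exp(L^{0.1})$. Dropping the
condition $(h,d)=1$ in Theorem~\ref{thm:typeI}, for odd $d$, therefore costs
$O(AL^2\exp(-L^{0.1}))$ in total. Thus
\begin{equation}\label{level}
\sum_{d\leq P^{0.51},\ d\text{ odd}}|E_d|\ll AL^{-2}.
\end{equation}

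Put $Z=P^\sigma$, and let $T_0$ be the sum of $a(n-1)\log n$ over $Z$-rough $n$.
Apply Chebyshev's identity. Proper prime powers contribute $O(PL/Z)$, so
\[
T_0=T_1+T_2+\sum_pa(p-1)\log p+o(A).
\]
Here $T_1$ and $T_2$ are sums of $a(pk-1)\log p$ over pairs with $pk$ $Z$-rough.
In $T_1$ we have $p\leq P^{0.505}$, and in $T_2$ we have $p>P^{0.505}$ and $k>Z$.

Let $\fS=2\prod_{\ell>2}(1-(\ell-1)^{-2})$. Mertens' theorem gives
\[
\prod_{2<\ell\leq Z}\Big(1-\frac1{\ell-1}\Big)
\sim\frac{\fS e^{-\gamma}}{\sigma L},\qquad
\prod_{2<\ell\leq z}\Big(1-\frac1{\ell-1}\Big)\sim\fS V.
\]
We apply \eqref{FL} at level $P^{0.005}$ to $T_0$, and to $T_1$ for each
$p\in(Z,P^{0.505}]$. The remainders are controlled by \eqref{level}. With
$\tau=0.495/\sigma$, the result is
\begin{equation}\label{T01}
T_0-T_1=\fS A\big(e^{-\gamma}(\tau+1)
+O(\sigma^{-1}e^{-0.005/\sigma})+o(1)\big),
\end{equation}
where the constant in the $O$-term is absolute.

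In $T_2$ we may replace the weight $1_{m\text{ prime}}\log m$ by
$V^{-1}1_{m\text{ is $z$-rough}}$. To see this, split the ranges of $m$ and $k$
into intervals of relative length $\Delta=L^{-J-4}$. Only $O(\Delta^{-2}L)$ boxes
are relevant. Discarding those that meet the boundary of $P<mk-1\leq2P$, and
making $\log m$ constant on each of the others, costs $O(\Delta PL^2)$.
Theorem~\ref{thm:typeII} bounds the remaining difference by
$O(\Delta^{-2}PL^{2-D})$. Both errors are $o(A)$ by \eqref{mass}.

After this replacement we have $k\leq3P^{0.495}$, and for an upper bound we may
drop the condition $m>P^{0.505}$. For each $k$ we sift by the odd primes up to
$z$, again at level $P^{0.005}$. This gives
\[
T_2\leq(\fS+o(1))A
\sum_{\substack{Z<k\leq3P^{0.495}\\ k\text{ is $Z$-rough}}}\frac1{\varphi(k)}
+o(A)
=\fS A\Big(\int_1^\tau\omega(u)\dd u+o(1)\Big),
\]
where $\omega$ is Buchstab's function \cite[\S7.2]{MV}. The integral equals
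$(\tau+1)\omega(\tau+1)-1$, and $\omega(u)=e^{-\gamma}+O(u^{-2})$. Comparing with
\eqref{T01}, we obtain
\[
\sum_pa(p-1)\log p\geq
\fS A\big(1+O(\sigma+\sigma^{-1}e^{-0.005/\sigma})+o(1)\big).
\]
This is $\gg A$ when $\sigma$ is a small enough absolute constant.
\end{proof}

\section{Character sums}\label{sec:characters}

Theorem~\ref{thm:qrh} enters only through the following standard consequence.

\begin{lemma}\label{lem:pnt}
For a character $\chi$ modulo $q$, real $t$ and $x\geq2$,
\[
\sum_{n\leq x}\Lambda(n)\chi(n)n^{it}
=1_{\chi\text{ principal}}\frac{x^{1+it}}{1+it}
+O\big(x^{9/10}\log^2(qx(2+|t|))\big).
\]
\end{lemma}

\begin{proof}
We may take $\chi$ primitive, at a cost $O(\log q\log x)$. All zeros of
$L(s,\chi)$ are at distance at least $1/40$ from the half-plane $\Re s\geq9/10$.
There, away from any pole, the partial fraction expansion gives
$L'(s,\chi)/L(s,\chi)\ll\log(q(2+|\Im s|))$; see
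\cite[Chapters 15 and 16]{Davenport}. Apply Perron's formula, truncated at a
height $\asymp x$ which keeps away from the point $1+it$, and move the contour
to $\Re s=9/10$. If that point lies outside the contour, the stated main term
is $O(1)$.
\end{proof}

For a finite set $\cB$ of primes, write
\[
m_\cB(\chi,t)=\frac1{|\cB|}\sum_{p\in\cB}\chi(p)p^{it}.
\]
A \emph{pair} will mean $(\xi,h)$, where $\xi$ is a primitive character of
conductor at most $X$, possibly the trivial one, and $h$ is an integer with
$|h|\leq X$. The next lemma uses the Hal\'asz--Montgomery method.

\begin{lemma}[Few large values]\label{lem:large}
Let $\cB$ be a set of at least $P^{1-4\theta}$ primes in $(P,3P]$. Then there
are $O(P^{1/25+5\theta})$ pairs $(\xi,h)$ such that $|m_\cB(\xi,t)|>P^{-1/50}$
for some $t\in[h,h+1)$.
\end{lemma}

\begin{proof}
Take $R$ such pairs $(\xi_j,h_j)$, with all $h_j$ of the same parity, and
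corresponding points $t_j$. For suitable $|c_j|=1$, the Cauchy--Schwarz
inequality gives
\[
R^2|\cB|P^{-1/25}\leq
\sum_{n\leq3P}\Lambda(n)\Big|\sum_jc_j\xi_j(n)n^{it_j}\Big|^2.
\]
Expand the square and apply Lemma~\ref{lem:pnt}. Main terms arise only when
$\xi_j=\xi_k$, and the points attached to one character are $1$-separated. The
right side is therefore $O(RP^{1+\theta}+R^2P^{9/10+2\theta})$. The second term
is negligible, since the left side is at least $R^2P^{24/25-4\theta}$.
\end{proof}

The auxiliary primes will be drawn from the following sets. For
$m\in\{12,72\}$, $(a,6)=1$ and $Q\leq y<y'\leq Q^3$, let $\cS(y,y';m,a)$ be the
set of primes $p\in(y,y']$ such that $p\equiv a\bmod m$ and $p-1$ has no prime
factor in $[5,P^2]$.

\begin{lemma}[Sifted primes]\label{lem:sifted}
For any pair $(\xi,h)$,
\[
\sum_{p\in\cS(y,y';m,a)}\xi(p)p^{ih}\log p
=\kappa\,\delta(\xi)\int_y^{y'}u^{ih}\dd u+O(y'/P).
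\]
Here $\kappa\asymp1/L$ depends only on $m$ and $P$, and $\delta(\xi)$ does not
depend on $y,y',h$. We have $\delta(1)=1$ and $|\delta(\xi)|\leq1$. Moreover
$|\delta(\xi)|\leq1/3$ if the conductor of $\xi$ does not divide $m$.
\end{lemma}

\begin{proof}
Let $\Theta(n)$ be the indicator that $n\equiv a\bmod m$ and that $n-1$ has no
prime factor in $[5,P^2]$. Let
$\Theta^\pm(n)=1_{n\equiv a\bmod m}\sum_{d\mid n-1}\lambda_d^\pm$, with weights
of level $Q^{1/20}$ for these primes. Let $f$ be the conductor of $\xi$, and let
$\mathbf n$ be a uniformly random reduced residue modulo
$72f\prod_{5\leq\ell\leq P^2}\ell$. Detecting the congruences by characters
modulo $md$ and using Lemma~\ref{lem:pnt}, we get
\[
\sum_{y<p\leq y'}\Theta^\pm(p)\xi(p)p^{ih}\log p
=\E\big[\Theta^\pm(\mathbf n)\xi(\mathbf n)\big]\int_y^{y'}u^{ih}\dd u
+O(y'PQ^{-1/20}).
\]
By \eqref{FL} we have
$\E[\Theta^+(\mathbf n)-\Theta^-(\mathbf n)]\ll e^{-L^2/40}$. This bound,
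together with the case $\xi=1$, $h=0$ of the last display, lets us replace
$\Theta^+$ by $\Theta$ on both sides with error $O(y'/P)$.

Take $\kappa=\E\,\Theta(\mathbf n)$, and let $\delta(\xi)$ be the mean of
$\xi(\mathbf n)$ conditional on $\Theta(\mathbf n)=1$. This mean is a product of
local factors, each of modulus at most $1$. At a prime $\ell\geq5$ dividing $f$
the factor is $0$ or $-1/(\ell-2)$. At $\ell\in\{2,3\}$ it is $0$ if $f$ contains
a higher power of $\ell$ than $m$ does.
\end{proof}

\section{The random products}\label{sec:construction}

We now construct the objects in Proposition~\ref{prop:model}. For each $i$ we
choose a \emph{family} of disjoint sets of primes, called \emph{blocks}. Then
$N_i$ is the product of one prime from each block, chosen uniformly and
independently. We omit the index $i$ where no confusion can arise.

\subsection*{The main blocks}
Put $s=\lfloor L^2\rfloor$. Some interval $(P',P'(1+P^{-2\theta})]$ with
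$P\leq P'\leq3P$ contains $\gg P^{1-2\theta}L^{-C}$ members of $\cP_i$. Choose
$r\equiv s\bmod2$ so that $Y=(P')^rQ^s$ satisfies
\[
Q^2\leq X/Y\leq9P^2Q^2.
\]
Then $r\leq P^\theta$ and $P^r=X^{1+o(1)}$. From the members of $\cP_i$ in this
interval, take $r$ disjoint \emph{main blocks}, each of size
$\lceil P^{1-4\theta}\rceil$.

Put $T=\lfloor L^4\rfloor$. Call a pair $(\xi,h)$ \emph{central} if the conductor
of $\xi$ divides $12$ and $|h|\leq T$. Let $\cE_i$ consist of the central pairs,
together with the pairs counted by Lemma~\ref{lem:large} for at least one main
block of the family. Then
\begin{equation}\label{sizeE}
|\cE_i|\leq P^{1/20}.
\end{equation}

\subsection*{The auxiliary blocks}
Write $p^\flat$ for the largest divisor of $p-1$ coprime to $6$.

\begin{lemma}\label{lem:aux}
For each $i$ there are \emph{auxiliary blocks}
\[
\cB_0\subset\cS\Big(\frac X{10Y},\frac XY;72,e_i\Big),\qquad
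\cB_1,\dots,\cB_s\subset\cS\big(Q,(1+L^{-3})Q;12,11\big),
\]
each of size $\lfloor L^{100}\rfloor$, with the following properties.
\begin{enumerate}[(a)]
\item If $(\xi,h)\in\cE_i$ is not central, then $|m_{\cB_j}(\xi,t)|\leq1/2$ for
$1\leq j\leq s$ and $t\in[h,h+1)$.
\item The distribution function of $\cB_0$ is within $O(L^{-40})$ of that of the
uniform measure on $(X/(10Y),X/Y]$.
\item The auxiliary blocks of the three families are all disjoint. The numbers
$pp^\flat$, as $p$ runs over their union, are pairwise coprime. No such $p$
divides the conductor of a character occurring in $\cE_1\cup\cE_2\cup\cE_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all $O(L^{102})$ primes independently from the stated sets, with
probabilities proportional to $\log p$.

For a prime in one of $\cB_1,\dots,\cB_s$ and a pair that is not central,
Lemma~\ref{lem:sifted} shows that $|\E\,\xi(p)p^{ih}|\leq1/3+o(1)$. Indeed, either
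$|\delta(\xi)|\leq1/3$, or $|h|>T$ and the mean of $u^{ih}$ over the interval is
$O(L^3/T)$. By Hoeffding's inequality, the mean over a block differs from this
expectation by more than $L^{-40}$ with probability $O(\exp(-L^{19}))$. By
\eqref{sizeE} we can take a union bound over all blocks and all pairs in $\cE_i$.
Changing $h$ to $t\in[h,h+1)$ alters the modulus of the mean by $O(L^{-3})$.
Hence (a) holds with probability $1-o(1)$. So does (b), on applying the same
argument to the distribution function at $\lceil L^{40}\rceil$ equally spaced
points.

A prime drawn from one of our sets $\cS(y,y';m,a)$ takes any given value with
probability $O(L^7/y')$. So a given $\ell>P^2$ divides $p(p-1)$ with probability
$O(L^7/P^2)$. Each $pp^\flat$ has $O(L^3)$ prime factors, all exceeding $P^2$,
and the conductors in (c) have at most $P$ prime factors altogether. Thus (c)
also holds with probability $1-o(1)$.
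\end{proof}

Let $R_i$ be the product of $p^\flat$ over the auxiliary primes of the $i$th
family. These integers have the properties required in
Proposition~\ref{prop:model}, and no prime in any block divides $W$.

The number $N=N_i$ is odd, squarefree and composite. Write $p_0$ for its prime
factor in $\cB_0$. Its other $r+s$ prime factors are congruent to $-1$ modulo
$12$, so $N\equiv e_i\bmod12$. For each of these we have $p-1\mid2M_i$. Also
$(p_0-1)/p_0^\flat$ equals $4,6,2,12$ for $e_i=5,7,11,13$ respectively, and in
each case this divides $N-1$. Therefore \eqref{korselt} holds whenever
$N\equiv1\bmod M_i$, which proves part (i).

Part (ii) follows from unique factorisation, since
$P^{-(1-4\theta)r}=X^{-1+4\theta+o(1)}$. We also record that
\begin{equation}\label{sizeN}
N/p_0=Y(1+O(1/L)),\qquad X/10\leq N\leq2X.
\end{equation}

\section{Exponential sum estimates}\label{sec:sums}

Fix $i$ and write $N,b,\nu,\cE$ for $N_i,b_i,\nu_i,\cE_i$. Throughout,
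$\rho\in\{3,4\}$. Put $H=X^{1/200}$, and let $\fM$ be the union of the disjoint
arcs
\[
\{a/q+\beta:|\beta|\leq H/U\}\qquad(0\leq a<q\leq H,\ (a,q)=1).
\]

\begin{lemma}[Minor arcs]\label{lem:minor}
We have $\int_{\T\setminus\fM}|\hat\nu|^\rho\ll U^{-1}X^{-1/1000}$.
\end{lemma}

\begin{proof}
Detecting $N\equiv b\bmod W$ by additive characters gives
\[
|\hat\nu(\alpha)|\leq W\max_j|\E\,e(\gamma_jN)|,\qquad \gamma_j=(\alpha+j)/W.
\]
For each $j$ choose a reduced fraction with $q\leq X/H$ and
$|\gamma_j-a/q|\leq H/(qX)$. If $\alpha\notin\fM$ then $q>H$.

Split the blocks into two groups, so that $N$ is a product of two independent
variables, each of size $X^{1/2+o(1)}$. By (ii), the product of the
$\ell^2$-norms of their laws is at most $X^{(-1+5\theta)/2}$. Vinogradov's
bilinear estimate (see \cite[\S13.4]{IK}) now gives
\[
|\E\,e(\gamma_jN)|\leq X^{(-1+5\theta)/2+o(1)}(X/q+X^{1/2}+q)^{1/2}.
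\]
Hence $\hat\nu\ll X^{-1/500}$ outside $\fM$. By Parseval's identity and (ii),
$\int_\T|\hat\nu|^2\leq W^2X^{-1+5\theta}$. The lemma follows.
\end{proof}

Now let $\alpha=a/q+\beta\in\fM$, and put $\lambda=U|\beta|$. Fix a smooth
function $w$, compactly supported in $(0,\infty)$ and equal to $1$ on
$[1/10,2]$. By \eqref{sizeN} and Fourier inversion,
\[
e(\beta N/W)=\int_\R K_\beta(t)N^{it}\dd t,\qquad
K_\beta(t)=\frac{X^{-it}}{2\pi}\int_\R w(e^u)e(\beta Ue^u)e^{-itu}\dd u.
\]
We use the second derivative test when $|t|\asymp\lambda$, and integration by
parts otherwise. This gives $K_\beta(t)\ll t^{-2}$ once $|t|$ exceeds a large
multiple of $1+\lambda$, and
\begin{equation}\label{K}
K_\beta(t)\ll\frac{(1+|t|)^{1/2}}{1+|t|+\lambda},\qquad
\int_\R|K_\beta(t)|\dd t\ll(1+\lambda)^{1/2}.
\end{equation}

Next put $g(m)=\frac14\varphi(W)1_{m\equiv b\bmod W}\,e(a(m-b)/(qW))$. Let $d$
run over the divisors of $q$ that are products of primes from distinct blocks of
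our family. The function $m\mapsto g(dm)$ has period $qW/d$, so on reduced
residues it has an expansion
\[
g(dm)=\sum_{\chi\bmod qW/d}c_{d,\chi}\chi(m).
\]
By Parseval's identity $\sum_\chi|c_{d,\chi}|^2\leq W$, whence
\begin{equation}\label{csum}
\sum_\chi|c_{d,\chi}|\leq Wq^{1/2}.
\end{equation}
Let $\Pi_d(\chi,t)$ be the product of $m_\cB(\chi,t)$ over the blocks of the
family that contain no prime factor of $d$. Since $N$ is squarefree and coprime
to $W$, sorting by the value of $d=(N,q)$ gives
\begin{equation}\label{expansion}
\hat\nu(\alpha)=e(-\beta b/W)\sum_d\Pr(d\mid N)\sum_{\chi\bmod qW/d}c_{d,\chi}
\int_\R K_\beta(t)d^{it}\Pi_d(\chi,t)\dd t.
\end{equation}
For $(\xi,h)\in\cE$, let $Z_{\xi,h}(\alpha)$ be the part of \eqref{expansion} in
which $\chi$ is induced by $\xi$ and $t\in[h,h+1)$.

\begin{lemma}[Major arc decomposition]\label{lem:major}
On $\fM$ we have
\[
\hat\nu=\sum_{(\xi,h)\in\cE}Z_{\xi,h}+O(X^{-1/80}).
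\]
The error term has $L^\rho(\fM)$-norm $O(U^{-1/\rho}H^{-1})$.
\end{lemma}

\begin{proof}
The range $|t|\geq X-1$ is negligible, because $K_\beta(t)\ll t^{-2}$ there. For
any other $(\chi,t)$ not accounted for by $\cE$, and any main block $\cB$, we
have
\[
|m_\cB(\chi,t)|\leq P^{-1/50}+\frac{\log X}{|\cB|}\leq2P^{-1/50}.
\]
The second term allows for the primes of $\cB$ that divide $q$. At most
$(1/200+o(1))r$ main blocks contain a factor of $d$, so
$\Pi_d(\chi,t)\ll X^{-1/55}$. By \eqref{K}, \eqref{csum} and the divisor bound,
these terms contribute at most $HX^{-1/55+o(1)}\ll X^{-1/80}$. The last assertion
holds since $\fM$ has measure $O(H^3/U)$.
\end{proof}

Factor each denominator as $q=q_1vq_2$. Here $q_1$ is composed of primes dividing
$W$, the factor $v$ is composed of auxiliary primes of any of the three
families, and $q_2$ is composed of the remaining primes. Let $v_i$ be the product
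of the distinct auxiliary primes of the $i$th family that divide $v$. Write
$\fM_v(R)$ for the union of the arcs with a given $v$ and with $q_2\geq R$.

\begin{lemma}[Mean value of one term]\label{lem:mean}
Let $(\xi,h)\in\cE$, and let $f$ be the conductor of $\xi$. Write $f=f_1f_2$,
where $f_1$ is composed of primes dividing $W$ and $(f_2,W)=1$. Then $Z_{\xi,h}$
vanishes unless $q_1=f_1/(f_1,W)$ and $f_2\mid q_2$. For $R\geq1$,
\[
\|Z_{\xi,h}\|_{L^\rho(\fM_v(R))}
\ll U^{-1/\rho}\,v_i\,v^{-1+1/\rho+6\theta}R^{-1/7}.
\]
If $(\xi,h)$ is not central, then the $L^\rho$-norm of $Z_{\xi,h}$ on the arcs
with $v=1$ and $q_2\leq P^{1/2}$ is $O(2^{-s}U^{-1/\rho})$.
\end{lemma}

\begin{proof}
Suppose that $\xi$ induces $\chi$ modulo $qW/d$. By Lemma~\ref{lem:aux}(c) we
have $(f,v)=1$, so $f_2\mid q_2$. Put $q_*=vq_2/d$, and factor
$\chi=\chi_1\chi_*$ into characters modulo $q_1W$ and $q_*$. Choose $b'$ with
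$db'\equiv b\bmod W$. Since $\varphi(qW/d)=q_1\varphi(W)\varphi(q_*)$, the
Chinese remainder theorem gives
\[
4|c_{d,\chi}|=\frac1{q_1\varphi(q_*)}
\Big|\sum_{j\bmod q_1q_*}\overline\chi(b'+Wj)\,e\Big(\frac{aj}{q_1q_*}\Big)\Big|
=\frac{|G_1G_*|}{\varphi(q_*)},
\]
where
\[
G_1=\frac1{q_1}\sum_{j\bmod q_1}\overline{\chi}_1(b'+Wj)\,
e\Big(\frac{a\overline{q}_*j}{q_1}\Big),\qquad
G_*=\sum_{j\bmod q_*}\overline{\chi}_*(b'+Wj)\,
e\Big(\frac{a\overline{q}_1j}{q_*}\Big).
\]
After a linear change of variable, $G_*$ is a Gauss sum at a reduced fraction,
for a character of conductor $f_2$. Hence $|G_*|\leq f_2^{1/2}$ by
\cite[Theorem 9.10]{MV}. The function $j\mapsto\chi_1(b'+Wj)$ has period
$f_1/(f_1,W)$, a divisor of $q_1$. As $(a,q_1)=1$, the sum $G_1$ vanishes unless
this period equals $q_1$. This proves the first assertion.

We have $|G_1|\leq1$ and $\sum_{a\bmod q_1}|G_1|^2=1$. Therefore
\[
\Big(\sum_{\substack{a\bmod q\\(a,q)=1}}|c_{d,\chi}|^\rho\Big)^{1/\rho}
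\leq\frac{(vq_2)^{1/\rho}f_2^{1/2}}{\varphi(vq_2/d)}.
\]
A prime $p$ in a main block divides $N$ with probability at most
$p^{-1+5\theta}$. It follows that $d\Pr(d\mid N)\leq v_iq_2^{5\theta}$, and so
\[
\sum_d\frac{\Pr(d\mid N)}{\varphi(vq_2/d)}\ll v_i(vq_2)^{-1+6\theta}.
\]
By \eqref{K}, uniformly in $h$,
\[
\int_\R\Big(\int_h^{h+1}|K_\beta(t)|\dd t\Big)^\rho\dd\beta\ll U^{-1}.
\]
Now use $|\Pi_d|\leq1$ and Minkowski's inequality in $d$. As $q_1$ is determined
by $\xi$, we find that
\[
\int_{\fM_v(R)}|Z_{\xi,h}|^\rho\ll U^{-1}v_i^\rho v^{1-\rho+6\rho\theta}
\sum_{q_2\geq R,\ f_2\mid q_2}
(f_2/q_2)^{\rho/2}q_2^{1-\rho/2+6\rho\theta}.
\]
Since $1-\rho/2+6\rho\theta\leq-\rho/7$, the sum is $O(R^{-\rho/7})$.

Finally, if $v=1$ and $q_2\leq P^{1/2}$, then no prime in any block divides $qW$.
Thus $d=1$ and $\chi$ agrees with $\xi$ on every block. For a pair that is not
central, Lemma~\ref{lem:aux}(a) then gives $|\Pi_1(\chi,t)|\leq2^{-s}$, and we
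use this in place of the trivial bound.
\end{proof}

It remains to examine the central pairs on the arc with $q=1$. There
$c_{1,\chi}=\overline\chi(b)/4$. For the four characters of conductor dividing
$12$ we have $\chi(N)=\chi(b)$. The central terms therefore add up to
\[
I(\beta)=e(-\beta b/W)\int_{-T}^{T+1}K_\beta(t)\,\E N^{it}\dd t.
\]

\begin{lemma}[The arc at zero]\label{lem:zero}
On $|\beta|\leq H/U$, the function $I-\hat\mu$ has $L^\rho$-norm
$O(U^{-1/\rho}L^{-1/3})$.
\end{lemma}

\begin{proof}
We have $\hat\mu(\beta)\ll(1+\lambda)^{-1}$, and \eqref{K} gives
$I(\beta)\ll L^6/\lambda$. These bounds suffice for $\lambda>L^{15}$.

Suppose that $\lambda\leq L^{15}$. If $t\notin[-T,T+1)$ and $|t|<X-1$, then
$|\E N^{it}|\leq2^{-s}$. This follows from Lemma~\ref{lem:aux}(a) when
$(1,\lfloor t\rfloor)\in\cE$, and from the definition of $\cE$ otherwise.
Completing the integral gives $I(\beta)=\E\,e(\beta N/W)+O(1/P)$.

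Now condition on $N/p_0=\vartheta Y$, where $\vartheta=1+O(1/L)$ by
\eqref{sizeN}. By Lemma~\ref{lem:aux}(b) and partial summation, the conditional
mean of $e(\beta N/W)$ is
\[
\frac{10}9\int_{1/10}^1e(\beta U\vartheta u)\dd u+O((1+\lambda)L^{-40}).
\]
Hence $I(\beta)\ll(1+\lambda)^{-1}$ and
$I(\beta)-\hat\mu(\beta)\ll(1+\lambda)/L$. Using the second bound for
$\lambda\leq L^{1/2}$ and the first for $L^{1/2}<\lambda\leq L^{15}$, we obtain
$\int|I-\hat\mu|^\rho\ll U^{-1}L^{(1-\rho)/2}$. The lemma follows.
\end{proof}

\section{Comparison with an interval}\label{sec:model}

We now prove part (iii) of Proposition~\ref{prop:model}. Let
$\mathfrak B=\bigcup_{v>1}\fM_v(1)$. These arcs need separate treatment, because
$N_i$ is divisible by each of its auxiliary primes far more often than a typical
integer is. Away from them we claim that
\begin{equation}\label{good}
\|\hat\nu_i-\hat\mu\|_{L^\rho(\T\setminus\mathfrak B)}
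\ll U^{-1/\rho}L^{-1/3}.
\end{equation}

Outside the arc at zero, $\hat\mu$ has $L^\rho$-norm $O(U^{-1/\rho}H^{-1/2})$. By
Lemmas~\ref{lem:minor}, \ref{lem:major} and~\ref{lem:zero}, only the following
terms $Z_{\xi,h}$ remain, all on arcs with $v=1$. We bound their total norm by
Lemma~\ref{lem:mean} and \eqref{sizeE}, omitting the factor $U^{-1/\rho}$.
\begin{itemize}
\item On the arcs with $q_2>P^{1/2}$, all the pairs together contribute
$O(P^{1/20-1/14})$.
\item On the arcs with $q_2\leq P^{1/2}$, the pairs that are not central
contribute $O(2^{-s}P^{1/20})$.
\item A central pair contributes only if $q_1=1$. If also $q>1$, then
$q=q_2>P^{\theta/2}$, since $q_2$ is coprime to $W_0$. These terms contribute
$O(TP^{-\theta/14})$.
\end{itemize}
This proves \eqref{good}. Since $\|\hat\mu\|_\rho\ll U^{-1/\rho}$, H\"older's
inequality gives both estimates in (iii) for the integrals over
$\T\setminus\mathfrak B$. We use $\rho=3$ for the first and $\rho=4$ for the
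second.

On $\mathfrak B$ the terms involving $\hat\mu$ are negligible. For $1<v\leq H$,
Lemmas~\ref{lem:major} and~\ref{lem:mean} give
\[
\|\hat\nu_i\|_{L^\rho(\fM_v(1))}
\ll U^{-1/\rho}P^{1/20}v_i\,v^{-1+1/\rho+6\theta}.
\]
No auxiliary prime belongs to two families, so $v_1v_2v_3\leq v$. By H\"older's
inequality,
\[
\int_{\fM_v(1)}\big(|\hat\nu_1\hat\nu_2\hat\nu_3|+|\hat\nu_1\hat\nu_2|^2\big)
\ll U^{-1}P^{1/5}v^{-1+24\theta}.
\]
Each $v$ is composed of primes from a set of size $O(L^{102})$, all exceeding
$Q$. Thus $\sum_{v>1}v^{-1/2}\ll L^{102}Q^{-1/2}$, and the total contribution of
$\mathfrak B$ is $O(1/(UP))$. This completes the proof of
Proposition~\ref{prop:model}. \qed

\section{Proof of Theorems \ref{thm:three} and \ref{thm:two}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $n$ be large and odd. Take $X=n$ and $\theta=\min\{10^{-5},\varepsilon/16\}$.
Choose $e_i\in\{5,7,11,13\}$ with $e_1+e_2+e_3\equiv n\bmod12$, and apply
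Propositions~\ref{prop:supply} and~\ref{prop:model}.

There are reduced residues $b_i$ modulo $W$ such that
\[
b_i\equiv e_i\bmod12,\qquad b_i\equiv1\bmod M_i,\qquad
b_1+b_2+b_3\equiv n\bmod W.
\]
Modulo the powers of $2$ and $3$ in $W$, take $b_1=e_1$ and $b_2=e_2$, and solve
for $b_3$. Modulo a power of a prime $\ell\geq5$, at most one of the $b_i$ is
prescribed, because the $M_i$ are pairwise coprime. Every residue to such a
modulus is a sum of two units, so the other two can be chosen.

Put $n'=(n-b_1-b_2-b_3)/W=U+O(1)$. Then $\mu*\mu*\mu(n')\gg1/U$, and part (iii)
gives
\[
\nu_1*\nu_2*\nu_3(n')=\mu*\mu*\mu(n')+O(U^{-1}L^{-1/3})\gg1/U.
\]
By (i), each triple $(k_1,k_2,k_3)$ counted on the left expresses $n$ as the sum
of the three Carmichael numbers $Wk_i+b_i$. By (ii), each has weight at most
$W^3X^{-3+15\theta}$. As $W=X^{o(1)}$, there are at least $n^{2-16\theta}$ such
triples.
\end{proof}

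\begin{proof}[Proof of Theorem \ref{thm:two}]
Take $\theta=10^{-5}$, so that $L\asymp\log\log X$. By dyadic summation it is
enough to consider even $n\in(X/2,X]$. Fix a $C$-supply.

As $n_0$ runs over the even classes modulo $W_0$, the mean number of primes in
$\cL_1\cup\cL_2$ that divide $n_0-1$ is $O(\log L)$. We discard the proportion
$O(L^{-1}\log L)$ of classes for which this number exceeds $L$, and fix one of the
others. Delete the primes dividing $n_0-1$ from $\cL_1$ and $\cL_2$. Delete from
$\cP_1$ and $\cP_2$ every $p$ for which $p-1$ is divisible by one of them. This
removes $O(PL\exp(-L^{1/10}))$ primes and leaves a $(C+1)$-supply. Apply
Proposition~\ref{prop:model} to it, with $e_1+e_2\equiv n_0\bmod12$ and any $e_3$.

Among the classes $n_1$ modulo $W$ that lie above $n_0$, all but a proportion
$\sum_{\ell\mid R_1R_2}1/\ell\leq1/P$ satisfy $(n_1-1,M_1M_2)=1$. For such a class
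there are reduced residues $b_1,b_2$ modulo $W$ with
\[
b_i\equiv e_i\bmod12,\qquad b_i\equiv1\bmod M_i,\qquad
b_1+b_2\equiv n_1\bmod W.
\]
Indeed, at a prime dividing $M_1M_2$ we use the two units $1$ and $n_1-1$, and at
other primes we argue as before.

Each $n\in(X/2,X]$ in this class has the form $Wk+b_1+b_2$ with
$U/2-2\leq k\leq U$, so $\mu*\mu(k)\gg1/U$. If $n$ is not a sum of two Carmichael
numbers, then $\nu_1*\nu_2(k)=0$. By Parseval's identity and (iii), the number of
such $k$ is
\[
\ll U^2\int_\T|\hat\nu_1\hat\nu_2-\hat\mu^2|^2\ll UL^{-2/3}.
\]
All these estimates are uniform in $n_0$ and $n_1$. Summing over the classes, we
find $O(XL^{-2/3})$ exceptions in all.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGP} W. R. Alford, A. Granville and C. Pomerance, There are infinitely
many Carmichael numbers. \emph{Ann. of Math.} \textbf{139} (1994), 703--722.

\bibitem{Davenport} H. Davenport, \emph{Multiplicative number theory}. 3rd ed.,
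Springer, 2000.

\bibitem{Erdos} P. Erd\H{o}s, On pseudoprimes and Carmichael numbers.
\emph{Publ. Math. Debrecen} \textbf{4} (1956), 201--206.

\bibitem{FR} \'E. Fouvry and M. Radziwi\l\l{}, Level of distribution of
unbalanced convolutions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{55}
(2022), 537--568.

\bibitem{Granville} A. Granville, with Claude, The number of Carmichael numbers
up to $x$. Preprint, 2026, arXiv:2612.25606.

\bibitem{Green} B. Green, Roth's theorem in the primes. \emph{Ann. of Math.}
\textbf{161} (2005), 1609--1636.

\bibitem{Harman} G. Harman, Watt's mean value theorem and Carmichael numbers.
\emph{Int. J. Number Theory} \textbf{4} (2008), 241--248.

\bibitem{Harper} A. J. Harper, Minor arcs, mean values, and restriction theory
for exponential sums over smooth numbers. \emph{Compos. Math.} \textbf{152}
(2016), 1121--1158.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}. American
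Mathematical Society, 2004.

\bibitem{LS} J. C. Lagarias and K. Soundararajan, Counting smooth solutions to
the equation $A+B=C$. \emph{Proc. Lond. Math. Soc.} \textbf{104} (2012),
770--798.

\bibitem{LarsenB} D. Larsen, Bertrand's postulate for Carmichael numbers.
\emph{Int. Math. Res. Not.} (2023), 13072--13098.

\bibitem{LarsenAP} D. Larsen, Carmichael numbers in all possible arithmetic
progressions. Preprint, 2025.

\bibitem{Lichtman} J. D. Lichtman, Primes in arithmetic progressions to large
moduli, and shifted primes without large prime factors. Preprint, 2022,
arXiv:2211.09641.

\bibitem{Matomaki} K. Matom\"aki, Carmichael numbers in arithmetic progressions.
\emph{J. Aust. Math. Soc.} \textbf{94} (2013), 268--275.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative number
theory I. Classical theory}. Cambridge University Press, 2007.

\bibitem{PD} OpenAI, The Poisson--Dirichlet law for prime predecessors.
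Preprint, 24 September 2026, \url{https://github.com/openai/math}.

\bibitem{QRH} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane
$\Re s>7/8$. Preprint, 30 September 2026, \url{https://github.com/openai/math}.

\bibitem{SSP} OpenAI, Weighted dilation graphs, smooth shifted primes and totient
fibers. Preprint, 24 September 2026, \url{https://github.com/openai/math}.

\bibitem{Vinogradov} I. M. Vinogradov, Representation of an odd number as a sum
of three primes. \emph{Dokl. Akad. Nauk SSSR} \textbf{15} (1937), 291--294.

\bibitem{Wright} T. Wright, Infinitely many Carmichael numbers in arithmetic
progressions. \emph{Bull. Lond. Math. Soc.} \textbf{45} (2013), 943--952.

\end{thebibliography}

\end{document}
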